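\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand\zz{\mathbb{Z}}
\newcommand\qq{\mathbb{Q}}
\newcommand\cc{\mathbb{C}}
\newcommand\kk{\mathbb{K}}
\newcommand\pp{\mathcal{P}}

\title{Breaking the Square Root Barrier\\ for the Shub--Smale $\tau$-Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\tau$-conjecture of Shub and Smale asserts that a nonzero polynomial computed from $1$ and $X$ with $s$ ring operations has at most $(1+s)^c$ integer roots, for a universal constant $c$. The baby-step/giant-step method of the 1970's shows that $c \geq 2$. We show that $c=2$ is not enough: a nonzero multiple of $(X-1)(X-2)(X-4)\cdots(X-2^{N-1})$ can be computed with $O(N^{0.4999})$ operations. More generally, we evaluate the $q$-factorial $\prod_{i<N}(1-xq^i)$ with $O(N^{0.4999})$ arithmetic operations, where previous algorithms need about $\sqrt N$. The proof carries over to integer roots the cancellations that recently refuted the $\tau$-conjecture for Newton polygons. The existence of some larger admissible $c$ remains open.
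\end{abstract}

\section{Introduction}

For a nonzero $f \in \zz[X]$, let $\tau(f)$ be the least number of additions, subtractions and multiplications needed to build $f$ from $1$ and $X$, and let $z(f)$ be the number of its distinct integer roots. Shub and Smale~\cite{SS} conjectured that
\begin{equation}\label{tau}
z(f) \leq (1+\tau(f))^c
\end{equation}
for a universal constant $c$, and derived $\mathsf{P}_\cc \neq \mathsf{NP}_\cc$ from this inequality. It is the fourth problem on Smale's list~\cite{Smale}.

Two more geometric versions were later put forward as approaches to lower bounds for the permanent. Both deal with sums of products of sparse polynomials. The real $\tau$-conjecture of Koiran~\cite{Koi} counts their real roots, and the conjecture of Koiran, Portier, Tavenas and Thomass\'e~\cite{KPTT} counts the edges of their Newton polygons. Hrube\v{s}~\cite{Hru} showed that the first implies the second. Very recently Frijio~\cite{Fri} refuted both, by writing $\sum_{a<N}(-1)^aX^aY^{a^2}$ as a sum of products of sparse polynomials of size $N^{o(1)}$. Meanwhile, quasipolynomial lower bounds for the permanent have been announced by other methods (see~\cite{PN} for precise statements). Of the three $\tau$-conjectures, only the original one is still standing.

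The counterexample of~\cite{Fri} says nothing about integer roots. Its roots are found by sign changes, which only require good estimates on the coefficients, whereas an integer root is an exact coincidence. Likewise, the subexponential circuits for multiples of $N!$ due to Cheng~\cite{Cheng} and Zhang~\cite{Zhang} work prime by prime, and do not yield polynomials with many roots. To our knowledge, the best examples for~(\ref{tau}) still come from the baby-step/giant-step method of Pollard and Strassen~\cite{Pol,Str76}. It computes $N!$, or a product of $N$ linear factors with roots in arithmetic or geometric progression, with about $\sqrt N$ operations. This bound was extended to holonomic sequences by the Chudnovskys~\cite{CC} and to $q$-holonomic sequences by Bostan and Yurkevich~\cite{BY}. Logarithmic factors have been saved, but the exponent $1/2$ has not moved.

In this paper we lower this exponent for geometric progressions. As a result, inequality~(\ref{tau}) fails for $c=2$, and even for $c=2.0004$. The numerical gain is small, and we do not disprove the conjecture. The point is that meeting in the middle is not the best way of producing integer roots.

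\subsection*{Organization of the paper}

In Section~\ref{factorials} we recall the baby-step/giant-step method and state our results. In Section~\ref{proof} we derive them from a bound on the cost of one bilinear map. This bound is proved in Section~\ref{bounds} by two different applications of the separation identity of~\cite{Fri}. The first one adapts the graph reduction of that paper. The second one uses the identity to absorb a small summation index into a large one, almost for free. We end with three open problems. The appendix contains proofs of the two results that we borrow: the separation identity, and a bound on rectangular matrix multiplication obtained by the method of~\cite{OAI}.

\section{$q$-Factorials}\label{factorials}

Throughout, $\kk$ is a field of characteristic $0$, and $q \in \kk$ is neither $0$ nor a root of unity. We write
$$(x;q)_N=\prod_{i=0}^{N-1}(1-xq^i).$$
Our algorithms are straight-line programs with operations $+,-,\times,\div$. They start from their inputs and from the constant $1$, and every operation is counted. They divide only by nonzero integers, by powers of $q$, and by products of factors $1-q^k$ with $k \geq 1$. In particular, one program works for all admissible $q$.

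We use the classical fact that $t$ linear polynomials can be multiplied together, and that a polynomial of degree at most $t$ can be evaluated at $t$ points, with $t(\log t)^{O(1)}$ operations~\cite[Chapter 10]{GG}.

\begin{example}[baby steps and giant steps]\label{bsgs}
Let $t=\lfloor \sqrt N\rfloor$. Expand $P(X)=(X;q)_t$ and evaluate it at the points $xq^{tj}$, $0\le j<t$. The product of these values is $(x;q)_{t^2}$, and only $O(t)$ factors of $(x;q)_N$ are missing. The total cost is $\sqrt N(\log N)^{O(1)}$.
\end{example}

This method pays for each coefficient of $P$ and for each value of $P$, and the number of factors that it produces is the product of these two numbers. To do better, we will evaluate a polynomial at many points in less time than it takes to write down its coefficients.

\begin{theorem}\label{main}
There is a straight-line program of length $O(N^{0.4999})$ which computes $(x;q)_N$ from $x$ and $q$.
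\end{theorem}

\begin{theorem}\label{roots}
For every $N \geq 1$ there is a nonzero integer $D_N$ such that
$$f_N(X)=D_N\prod_{i=0}^{N-1}(X-2^i)$$
satisfies $\tau(f_N)=O(N^{0.4999})$. Consequently, inequality~(\ref{tau}) is false for every $c \leq 2.0004$.
\end{theorem}

\begin{remark}
The Newton polygon of $(X;Y)_N$ has $2N$ edges, and its lower vertices are the points $(k,k(k-1)/2)$. Up to a linear change of coordinates, this is the parabola of~\cite{KPTT,Fri}. Here, however, we must also compute all the coefficients inside the polygon, since the roots would not be exact without them.
\end{remark}

\section{Proof of Theorem~\ref{main}, and Elimination of Divisions}\label{proof}

For an integer $n$ divisible by $324$ we set
\begin{equation}\label{param}
t=2^{82n},\qquad b=t^{1/648}=2^{41n/324}.
\end{equation}
The next result will be proved in Section~\ref{bounds}.

\begin{proposition}\label{bilinear}
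There is an integer $n_0$ with the following property. Let $n$ be a multiple of $n_0$, and let $\alpha,\beta,\gamma$ be integers between $0$ and $t^3$. Given $q$ and elements $u_i,\rho_{l,m}$ of $\kk$, the $t$ values
\begin{equation}\label{map}
v_j=\sum_{0\le i<t}\ \sum_{0\le l,m<b}u_i\,\rho_{l,m}\,q^{\alpha ij+\beta il+\gamma jm}\qquad(0\le j<t)
\end{equation}
can be computed with $O(2^{82.0465\,n})$ operations.
\end{proposition}

Note that $t\sqrt b>2^{82.063\,n}$. It is this comparison that matters, because one evaluation of~(\ref{map}) will produce about $t^2b$ factors.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $B=tb-1$, and write
$$P(X)=(X;q)_B=\sum_{0\le k<tb}c_kX^k.$$
We will compute the $t$ values $P(xq^{Bj})$, $0 \le j<t$. Comparing coefficients in the identity $(1-X)P(qX)=(1-q^BX)P(X)$ gives
\begin{equation}\label{rec}
c_0=1,\qquad c_{k+1}=c_k\,\frac{q^B-q^k}{1-q^{k+1}}.
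\end{equation}
For $0\le m<b$, define the polynomial
$$R_m(Y)=\prod_{s=0}^{m-1}(q^B-q^sY)\prod_{s=m+1}^{b-1}(1-q^sY)=\sum_{0\le l<b}R_{l,m}Y^l.$$
By $m$ applications of~(\ref{rec}) we obtain, for $0 \le i<t$,
\begin{equation}\label{block}
c_{bi+m}=h_i\,R_m(q^{bi}),\qquad\text{where } h_i=\frac{c_{bi}}{R_0(q^{bi})}.
\end{equation}
The $tb$ coefficients of $P$ are thus encoded by two tables, of sizes $t$ and $b^2$.

Both tables are cheap. The $R_{l,m}$ can be computed with $O(b^3+n)$ operations. We evaluate $R_0$ and $R_{b-1}$ at the $t$ points $q^{bi}$ with $t(\log t)^{O(1)}$ operations. The $h_i$ then follow with $O(t)$ further operations, since
$$c_{b(i+1)}=h_i\,R_{b-1}(q^{bi})\,\frac{q^B-q^{bi+b-1}}{1-q^{bi+b}}.$$
Substituting~(\ref{block}) into $P$, we find that
$$P(xq^{Bj})=\sum_{i<t}\ \sum_{l,m<b}(h_ix^{bi})\,(R_{l,m}x^m)\,q^{Bb\,ij+b\,il+B\,jm}.$$
This is of the form~(\ref{map}). By Proposition~\ref{bilinear}, these $t$ values cost $O(2^{82.0465\,n})$ operations altogether.

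Given $N$, choose the least positive multiple $n$ of $n_0$ such that $Bt\geq N$. Then $t^2b=O(N)$. With $J=\lfloor N/B\rfloor\le t$ we have
$$(x;q)_N=(xq^{BJ};q)_{N-BJ}\prod_{j<J}P(xq^{Bj}).$$
The first factor has length less than $B\le t^2$, so it costs $t(\log t)^{O(1)}$ operations by Example~\ref{bsgs}. To conclude, observe that $t^2b=2^{(164+41/324)n}$ and that $0.4999\,(164+41/324)>82.0468$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{roots}]
Run the program of Theorem~\ref{main} in $\kk=\qq(X)$ with $x=X$ and $q=1/2$. Every divisor is then a nonzero rational number. We can therefore represent each intermediate result by a numerator in $\zz[X]$ and a nonzero integer denominator, and simulate each operation by at most four ring operations. The last numerator belongs to $\zz[X]$ and is a nonzero constant multiple of the monic polynomial $\prod_{i<N}(X-2^i)$. It has $N$ integer roots. The last assertion follows since $0.4999\times2.0004<1$.
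\end{proof}

\section{Upper Bounds from Separation Arguments}\label{bounds}

In this section we prove Proposition~\ref{bilinear}. Let $\pp(e)$ be the set of partitions of the integer $e\ge0$, and let $p(e)=|\pp(e)|$. We need the classical estimates (see~\cite[Chapter 14]{Apo})
\begin{equation}\label{HR}
p(e)\le 2^{\kappa\sqrt e},\qquad \log_2p(e)\sim\kappa\sqrt e,\qquad\text{where }\kappa=\frac{\pi\sqrt{2/3}}{\ln2}<4.
\end{equation}
Our main tool is Lemma~3.1 of~\cite{Fri}. That paper points to a related decomposition in~\cite[Appendix B]{SAT}. We write $[E]$ for the indicator of a condition $E$.

\begin{theorem}\label{sep}
Let $L=e_0+e_1$. There are rational-valued functions $F_0,\ldots,F_{2L}$ such that for all $w,w'\in\pp(e_0)$ and $y,y'\in\pp(e_1)$,
$$[w=w']\,[y=y']=\sum_{s=0}^{2L}F_s(w,y,w',y').$$
Moreover, each $F_s$ has two factorizations with rational coefficients,
\begin{align}
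F_s(w,y,w',y')&=\sum_{\pi}U(\pi;w,y)\,V(\pi;w',y'),\label{row}\\
F_s(w,y,w',y')&=\sum_{\pi}\tilde U(\pi;w,y')\,\tilde V(\pi;w',y).\label{col}
\end{align}
In~(\ref{row}), $\pi$ ranges over $\{1,\ldots,(s+1)^2\}\times\pp(s)$. In~(\ref{col}), it ranges over the same set with $s$ replaced by $2L-s$.
\end{theorem}

We will only apply this theorem with $L$ bounded independently of $n$. The rational numbers involved thus belong to a fixed finite list, and can be built from $1$ with $O(1)$ operations. We also need a bound on rectangular matrix multiplication.

\begin{theorem}\label{rect}
Fix an odd integer $k\ge3$ and $\varepsilon>0$. An $M\times M$ matrix can be multiplied by an $M\times M^k$ matrix with $O(M^{k+1+1/k+\varepsilon})$ operations, using finitely many rational constants.
\end{theorem}

Both theorems are proved in the appendix. From now on we write $\nu=\log_2t=82n$, and we view $y=(l,m)$ as a string of $\nu/324$ bits. An \emph{$r$-product} is a function of $(i,j,y)$ of the form
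$$\prod_{a=1}^rT_a(i_a,j_a,y_a).$$
Here the bits of $i$ are distributed, in any manner, into $r$ groups $i_1,\ldots,i_r$ of equal size, and similarly for $j$ and for $y$. The functions $T_a$ are arbitrary. We call them the \emph{tables} of the product.

Our first lemma splits the kernel of~(\ref{map}) into a few $r$-products. Its proof follows~\cite[Sections 2, 4 and 5]{Fri}, with two changes: the digits are not summed over, and all edges have bounded weight.

\begin{lemma}\label{split}
For every $\varepsilon>0$ there are integers $r$ and $n_1$, with $r\ge1/\varepsilon$ and $r$ divisible by $82$, such that the following holds for all multiples $n$ of $n_1$. The function $q^{\alpha ij+\beta il+\gamma jm}$ is a sum of at most $t^\varepsilon$ $r$-products. The distribution of the bits may vary from one product to the next. The tables of each product can be computed from $q$ with $O(t)$ operations.
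\end{lemma}

\begin{proof}
We choose the parameters in the following order. First, $\mu$ is an integer with $72\cdot2^{-\mu/2}\le\varepsilon$. Next, $r$ is a multiple of $82\cdot648$ which exceeds $1/\varepsilon$ and $72\mu+4$, and $g=r^{2^\mu}$. Then $d$ is so large that
$$p(d^2)\ge2^d\qquad\text{and}\qquad(4^\mu d^2+1)^{27/d}\le2^{\varepsilon/2}.$$
Finally, $n_1$ is chosen so that $\nu=g^2\sigma$, where $\sigma$ is a multiple of $2d$ and $\sigma\ge8g\log_2(2g)$.

A \emph{network} is a directed multigraph, possibly with loops. Each edge has a weight $e\ge0$, and each of its two ends carries a label in $\pp(e)$. Each vertex owns some of the bits of $i,j,l,m$. It also has a table, which is a function of these bits and of the labels of the ends at this vertex. The \emph{value} of the network is the sum of the products of the tables, over all labelings in which the two ends of each edge agree. It is a function of $(i,j,l,m)$.

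\medskip\noindent\emph{The initial network.}
The vertices are $0,\ldots,g-1$. Write
$$i=\sum_{0\le a,s<g}i_{a,s}\,2^{\sigma(a+gs)},\qquad 0\le i_{a,s}<2^\sigma,$$
and give the digits $i_{a,s}$ to vertex $a$. Set $I_a(Z)=\sum_si_{a,s}Z^s$ and $I(Z)=\sum_a2^{\sigma a}I_a(Z)$, so that $i=I(2^{\sigma g})$. Define $J_a,L_a,M_a$ and $J,L,M$ in the same way from $j,l,m$. For $l$ and $m$ only the digits with $s<g/648$ occur. Hence each vertex owns a fraction $1/g$ of the bits of each of the four integers.

The polynomial $\Phi=\alpha IJ+\beta IL+\gamma JM$ has degree less than $2g$. By Lagrange interpolation,
$$\alpha ij+\beta il+\gamma jm=\Phi(2^{\sigma g})=\sum_{u=0}^{2g-1}\theta_u\Phi(u).$$
Up to sign each $\theta_u$ is a product of two binomial coefficients, so it is an integer, and $|\theta_u|\le t^2$.

Vertex $a$ sends to vertex $a'$ the eight values of $I_a,J_a,L_a,M_a$ at the points $a'$ and $a'+g$. They are smaller than $2^\sigma(2g)^g$, so the message fits in $9\sigma$ bits. We cut it into $9\sigma/d$ words of $d$ bits. Each word is encoded by a partition of $d^2$, and gets its own edge of weight $d^2$ from $a$ to $a'$.

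The table of $a'$ is zero unless its outgoing labels encode the correct messages and its incoming labels encode messages in the above range. In that case it equals $q^{\theta_{a'}\Phi(a')+\theta_{a'+g}\Phi(a'+g)}$, where the exponent is computed from the incoming messages. Each entry costs $O(\nu)$ operations by repeated squaring. The value of this network is $q^{\alpha ij+\beta il+\gamma jm}$. It has $m_0=9\nu/d$ edges, and their total weight is $E=9\nu d$.

\medskip\noindent\emph{One round of reduction.}
Suppose that the vertex set is a grid $W\times W$ with $|W|$ even, and that all ordered pairs of vertices are joined by the same even number $k$ of edges. Color half of each bundle red and the other half blue. Match the red edges $(a,a')\to(c,c')$ with the blue edges $(a,c')\to(c,a')$.

Consider a matched pair. Let $w,w'$ be the labels at the tail and head of the red edge, and $y,y'$ those of the blue edge. Then $w,y$ lie in row $a$ and $w',y'$ in row $c$, while $w,y'$ lie in column $a'$ and $w',y$ in column $c'$.

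Apply Theorem~\ref{sep} to all pairs, and consider one term of the resulting sum, that is, one choice of $s$ for each pair. The sums $\sum s$ and $\sum(2L-s)$ over all pairs add up to twice the total weight. So one of them is at most the total weight.

Suppose that it is the first one. We use~(\ref{row}) for every pair and fix the first component of every $\pi$. We then merge each row into a single vertex. Its table is the sum, over the labels of all old ends in the row, of the product of the old tables and of the factors $U,V$ attached to the row. Each pair becomes one edge $a\to c$ of weight $s$, labeled by the second component of $\pi$. If it is the second sum that is small, we use~(\ref{col}) and merge the columns instead.

The value of the network is now a sum of values of networks on $W$, with at most $(2L+1)^3$ choices for each pair. In each new network all ordered pairs are joined by $k|W|^2/2$ edges, which is again even. The number of edges is halved, the total weight does not increase, and the largest weight is at most multiplied by $4$.

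\medskip\noindent\emph{Conclusion.}
After $\mu$ rounds, $r$ vertices are left, and each one comes from $g/r$ initial vertices. We have processed fewer than $m_0$ pairs, all with $2L\le4^\mu d^2$. The number of final networks is therefore at most
$$(4^\mu d^2+1)^{3m_0}\le t^{\varepsilon/2}.$$
A final network has $m_0/2^\mu$ edges, of total weight at most $E$. By~(\ref{HR}) and the Cauchy--Schwarz inequality, its number of labelings is at most
$$2^{4\sqrt{m_0E/2^\mu}}=t^{36\cdot2^{-\mu/2}}\le t^{\varepsilon/2}.$$
Each labeling gives an $r$-product.

It remains to compute the tables. An entry is a sum over the labels of all the ends that were absorbed by a final vertex. Consider the network obtained after $h<\mu$ rounds. Exactly $2m_0/(2^hr)$ of its ends are absorbed by this vertex, and each has at most $2^{4\cdot2^hd}$ possible labels. Hence the sum has at most $t^{72\mu/r}$ terms. Each term is a product of $O(\nu)$ constants and initial entries. A table has at most $t^{4/r}$ entries, so the cost is $\nu^{O(1)}t^{(72\mu+4)/r}=O(t)$.
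\end{proof}

Suppose now that the kernel is a single $r$-product. For each value of $y$ it is a Kronecker product of small matrices, and can be applied in time $t^{1+O(1/r)}$. But there are $b^2$ values of $y$, and we cannot even afford a factor $\sqrt b$.

To avoid this factor we set aside $n$ bits of $j$, and we apply Theorem~\ref{sep} to these bits and to $n/4$ bits of $y$. Instead of $n+n/4$ bits, the index $\pi$ that replaces them will have only about $\sqrt{n^2+(n/4)^2}$ bits.

\begin{lemma}\label{absorb}
Let $r$ be a multiple of $82$, and let $n$ be a multiple of a suitable constant depending on $r$. Given $u$, $\rho$ and the tables of an $r$-product, the $t$ values
$$v(j)=\sum_{i,y}u(i)\,\rho(y)\prod_{a=1}^rT_a(i_a,j_a,y_a)$$
can be computed with $O(2^{(82.0463+164/r)n})$ operations.
\end{lemma}

\begin{proof}
Call the first $r/82$ groups \emph{spare} and the others \emph{active}. The spare groups contain $n$ bits of $i$, $n$ bits of $j$ and $n/324$ bits of $y$. The active groups contain $81n$ bits of $i$, $81n$ bits of $j$ and $n/4$ bits of $y$.

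We treat separately each of the $2^{n/324}$ values of the spare bits of $y$, and add up the results. Fix such a value. The spare tables are now square matrices. We apply them to $u$ one after the other, at cost $O(t^{1+1/r})$. From now on $i,j,y$ denote the active bits only, $w$ denotes the spare bits of the output index, and $u(w,i)$ is the array just obtained. What remains to be computed is
\begin{equation}\label{insert}
v(w',j)=\sum_{w,i,y,y'}[w=w']\,[y=y']\;u(w,i)\,\rho(y)\prod_{a\text{ active}}T_a(i_a,j_a,y'_a).
\end{equation}

Let $d$ be a large constant and $G=n/(4d)$. Cut $y$ into $G$ words of $d$ bits, each contained in one active group. Cut $w$ into $G$ words of $4d$ bits, and pair them with the words of $y$. We call such a pair a \emph{cell}. Each cell is thus attached to one active group.

Let $e_0,e_1$ be the least integers with $p(e_0)\ge2^{4d}$ and $p(e_1)\ge2^d$. We encode the words of a cell by partitions of $e_0$ and $e_1$. By~(\ref{HR}), the integer $L=e_0+e_1$ satisfies $\kappa\sqrt L\sim\sqrt{17}\,d$ as $d\to\infty$. Set
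$$\Lambda=(2L+1)^{2G}\,2^{\kappa G\sqrt L},$$
and note that $\Lambda\ge2^n$. We fix $d$ so large that
\begin{equation}\label{cells}
(2L+1)^G\Lambda\le2^{(\sqrt{17}/4+10^{-5})n}\qquad\text{and}\qquad(2L+1)^2\,2^{\kappa\sqrt{2L}}\le2^{8d}.
\end{equation}

Apply Theorem~\ref{sep} in every cell. This splits~(\ref{insert}) into $(2L+1)^G$ terms, indexed by tuples $(s_1,\ldots,s_G)$. We compute them one at a time. There are two cases.

\medskip\noindent\emph{First case: $\sum s_h\le GL$.}
We use~(\ref{row}) in every cell. Let $\pi=(\pi_1,\ldots,\pi_G)$, and let $U$ and $V$ now denote the products over all cells. By~(\ref{HR}) and the concavity of the square root, $\pi$ takes at most $\Lambda$ values. Our term is
$$\sum_{\pi,i}K(w',j;\pi,i)\sum_wZ(\pi,w)\,u(w,i),$$
where
$$Z(\pi,w)=\sum_yU(\pi;w,y)\rho(y),\qquad K(w',j;\pi,i)=\sum_{y'}V(\pi;w',y')\prod_aT_a(i_a,j_a,y'_a).$$

The matrix $Z$ is computed by brute force, with $O(2^{3n})$ operations. To multiply it by the $2^n\times2^{81n}$ matrix $u$, we cut it into at most $2\Lambda/2^n$ square blocks. By Theorem~\ref{rect} with $k=81$, this product costs
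\begin{equation}\label{cost1}
O\bigl(\Lambda\,2^{(81+1/81+10^{-5})n}\bigr).
\end{equation}

The crucial point is that $K$ does not involve $\rho$. Since each cell is attached to a single group, the sum over $y'$ factorizes, and $K$ is a Kronecker product of one matrix per active group. By the second inequality in~(\ref{cells}), each of these matrices has at most $t^{2/r}$ rows and at most $t^{2/r}$ columns. They can all be written down with $O(n2^{5n})$ operations.

We apply them one after the other, beginning with those that have fewer rows than columns. The size of the current array first decreases and then increases. So it never exceeds the larger of its initial and final sizes, which is at most $\Lambda2^{81n}$. The cost of applying $K$ is therefore
\begin{equation}\label{cost2}
O\bigl(\Lambda\,2^{81n}\,t^{2/r}\bigr).
\end{equation}

\medskip\noindent\emph{Second case: $\sum s_h>GL$.}
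Now $\sum(2L-s_h)<GL$, and we use~(\ref{col}) in every cell. Again $\pi$ takes at most $\Lambda$ values. Our term is
$$\sum_\pi\tilde Z(w',\pi)\sum_{w,i}\tilde K(\pi,j;w,i)\,u(w,i),$$
where
$$\tilde Z(w',\pi)=\sum_y\tilde V(\pi;w',y)\rho(y),\qquad\tilde K(\pi,j;w,i)=\sum_{y'}\tilde U(\pi;w,y')\prod_aT_a(i_a,j_a,y'_a).$$
We perform the same two steps in the opposite order: first the Kronecker product $\tilde K$, then the multiplication by $\tilde Z$, block by block. The bounds~(\ref{cost1}) and~(\ref{cost2}) are unchanged.

\medskip
We multiply these costs by the number $2^{n/324}(2L+1)^G$ of terms and use~(\ref{cells}). The total is $O(2^{(\xi+164/r)n})$, where
$$\xi=81+\frac{\sqrt{17}}4+\frac1{81}+\frac1{324}+2\cdot10^{-5}<82.0463.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bilinear}]
Apply Lemma~\ref{split} with $\varepsilon=10^{-7}$, then apply Lemma~\ref{absorb} to each product and add up the results. The cost is $O(2^{(82.0463+164\varepsilon+82\varepsilon)n})$, which is $O(2^{82.0465\,n})$.
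\end{proof}

\begin{remark}
Theorem~\ref{rect} serves only to obtain an explicit exponent. The same argument, with $81$ replaced by a large $k$, gives some exponent below $1/2$ from the theorem of Lotti and Romani~\cite{LR} that the exponent of this rectangular product is $k+1+o(1)$. Indeed, we only need $\sqrt{17}/4-1$ to be smaller than $1/16$.
\end{remark}

\section{Final Remarks}

We have shown that straight-line programs of length $s$ can produce more than $s^{2.0004}$ integer roots, and that $q$-factorials can be evaluated faster than by baby steps and giant steps. Here are three questions that we have not been able to answer.

\begin{enumerate}
\item Can the exponent $0.4999$ be made arbitrarily small? This would give a negative answer to Smale's fourth problem. Our constants are far from optimal, but the reduction of Section~\ref{proof} has a limit of its own. It handles tables of sizes $t$ and $b^2$ and produces about $t^2b$ factors, so it cannot go below $N^{2/5}$.

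\item Can $N!$, or the polynomial $\prod_{i\le N}(X-i)$, be computed with $O(N^{1/2-\delta})$ operations for some $\delta>0$? Our program divides by $1-q^k$ and cannot be specialized at $q=1$.

\item The weak $\tau$-conjecture of~\cite[Theorem 1]{KPTT} allows $2^{(m+\log kt)^c}$ edges, for some $c<2$, in the Newton polygon of a sum of $k$ products of $m$ polynomials with $t$ monomials. For $1<c<2$ it is not refuted by the construction of~\cite{Fri}. Is it true?
\end{enumerate}

{\small
\begin{thebibliography}{99}
\bibitem{Apo} T.~M. Apostol. \emph{Introduction to Analytic Number Theory}. Springer, 1976.
\bibitem{BY} A. Bostan and S. Yurkevich. Fast computation of the $N$-th term of a $q$-holonomic sequence and applications. \emph{J. Symbolic Comput.} 115 (2023), 96--123.
\bibitem{Cheng} Q. Cheng. On the ultimate complexity of factorials. \emph{Theoret. Comput. Sci.} 326 (2004), 419--429.
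\bibitem{CC} D.~V. Chudnovsky and G.~V. Chudnovsky. Approximations and complex multiplication according to Ramanujan. In \emph{Ramanujan Revisited}, Academic Press, 1988.
\bibitem{SAT} Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, October 2026, as cited in~\cite{Fri}.
\bibitem{Fri} D. Frijio. A disproof of the $\tau$-conjecture for Newton polygons. arXiv:2612.49731.
\bibitem{GG} J. von zur Gathen and J. Gerhard. \emph{Modern Computer Algebra}. Cambridge University Press, third edition, 2013.
\bibitem{Hru} P. Hrube\v{s}. On the distribution of runners on a circle. \emph{European J. Combin.} 89 (2020), 103137.
\bibitem{Koi} P. Koiran. Shallow circuits with high-powered inputs. In \emph{Innovations in Computer Science}, 2011, 309--320.
\bibitem{KPTT} P. Koiran, N. Portier, S. Tavenas and S. Thomass\'e. A $\tau$-conjecture for Newton polygons. \emph{Found. Comput. Math.} 15 (2015), 185--197.
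\bibitem{LR} G. Lotti and F. Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.} 23 (1983), 171--185.
\bibitem{OAI} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, 2026.
\bibitem{Pol} J.~M. Pollard. Theorems on factorization and primality testing. \emph{Proc. Cambridge Philos. Soc.} 76 (1974), 521--528.
\bibitem{PN} M. Prunescu and R. Negulescu. One equality test over the complex numbers. arXiv:2612.33365.
\bibitem{SS} M. Shub and S. Smale. On the intractability of Hilbert's Nullstellensatz and an algebraic version of ``$NP\neq P$?''. \emph{Duke Math. J.} 81 (1995), 47--54.
\bibitem{Smale} S. Smale. Mathematical problems for the next century. \emph{Math. Intelligencer} 20 (1998), 7--15.
\bibitem{Str76} V. Strassen. Einige Resultate \"uber Berechnungskomplexit\"at. \emph{Jahresber. Deutsch. Math.-Verein.} 78 (1976), 1--8.
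\bibitem{Str88} V. Strassen. The asymptotic spectrum of tensors. \emph{J. Reine Angew. Math.} 384 (1988), 102--152.
\bibitem{Zhang} L. Zhang. Unconditional subexponential arithmetic circuits for positive factorial multiples. arXiv:2610.28338.
\end{thebibliography}
}

\appendix
\section*{Appendix: proofs of Theorems~\ref{sep} and~\ref{rect}}

The notation of this appendix is independent of the rest of the paper.

\subsection*{The separation identity}

We restate the proof of~\cite{Fri} in terms of generating functions. For $k,j\ge1$, let $B_{kj}(z)$ be the coefficient of $x^{j-1}$ in
$$k(1-z)(1-x)^{k-1}(1-zx)^{-k-1}.$$
It is a polynomial of degree at most $j$, and $B_{kj}(1)=0$. Since
$$(1-zx)(1-zx')-z(1-x)(1-x')=(1-z)(1-zxx'),$$
the formula $\sum_kku^{k-1}=(1-u)^{-2}$ gives
$$(1-z)^2\sum_{k\ge1}\frac{kz^k\,((1-x)(1-x'))^{k-1}}{((1-zx)(1-zx'))^{k+1}}=\frac z{(1-zxx')^2}.$$
Extracting coefficients, we obtain the identity of formal series
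\begin{equation}\label{orth}
\sum_{k\ge1}\frac{z^k}kB_{kj}(z)B_{kj'}(z)=jz^j\,[j=j'].
\end{equation}

Take variables $a_k,b_k,c_k,d_k$ of weight $k$, and set
\begin{align*}
Q=\sum_kkz^k(a_kc_k+b_kd_k)&+\sum_{k,j}z^kB_{kj}(z)\,(a_kd_j+c_kb_j)\\
&+\sum_{k,j}z^jB_{kj}(1/z)\,(a_kb_j+c_kd_j).
\end{align*}
For a partition $w$, let $a^w$ be the product of the $a_k$ over the parts $k$ of $w$. Let $H(w,y,w',y';z)$ be the coefficient of $a^wb^yc^{w'}d^{y'}$ in $\exp Q$.

In $Q$, the coefficient of a monomial of weight $e$ is a polynomial $h(z)$ of degree at most $e$. Exchanging $b$ and $d$ turns it into $z^eh(1/z)$. Hence $H$ has degree at most $2L$, and
\begin{equation}\label{swap}
H(w,y',w',y;z)=z^{2L}H(w,y,w',y';1/z).
\end{equation}
At $z=1$ only the first sum in $Q$ remains. So $H(w,y,w',y';1)=n(w)n(y)[w=w'][y=y']$, for some nonzero rational numbers $n(w),n(y)$. We define $F_s$ as the coefficient of $z^s$ in $H/(n(w)n(y))$.

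By~(\ref{orth}), the terms of $Q$ that link a variable $a$ or $b$ to a variable $c$ or $d$ add up to
$$\sum_k\frac{z^k}k\Bigl(ka_k+\sum_jB_{kj}b_j\Bigr)\Bigl(kc_k+\sum_jB_{kj}d_j\Bigr).$$
Expanding the exponential of this sum yields
$$H=\sum_{e\ge0}z^e\sum_{\pi\in\pp(e)}C_\pi(w,y;z)\,C'_\pi(w',y';z),$$
where $C_\pi$ and $C'_\pi$ are polynomials in $z$. The coefficient of $z^s$ is therefore a sum of at most $(s+1)^2p(s)$ products of a function of $(w,y)$ by a function of $(w',y')$. This gives~(\ref{row}), and~(\ref{col}) follows from~(\ref{swap}).~$\Box$

\subsection*{Rectangular matrix multiplication}

Inequality~(\ref{share}) below and the two degenerations in Step~2 are the ingredients of the proof in~\cite{OAI} that square matrices can be multiplied with exponent $9/4$. We only combine them for a different shape, and we claim no novelty for the resulting bound.

We consider complex tensors in $A\otimes B\otimes C$. A \emph{spectral point} is a nonnegative function $\lambda$ on tensors which is additive under direct sums, multiplicative under tensor products, monotone under degeneration, and equal to $1$ on tensors of rank one. Strassen~\cite{Str88} proved that
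$$\lim_{n \to \infty}\operatorname{rank}(T^{\otimes n})^{1/n}=\max_\lambda\lambda(T).$$

Fix $\lambda$. Its value on an identity matrix of size $M$ between $A$ and $B$ is multiplicative and monotone in $M$, so it equals $M^d$ for some $d\in[0,1]$. Define $e$ and $f$ in the same way for the pairs $(A,C)$ and $(B,C)$. The product of a $2\times2$ matrix by a $2\times2^k$ matrix has value $2^{kd+e+f}$, and we will show that
\begin{equation}\label{goal}
kd+e+f\le k+1+1/k.
\end{equation}
This implies the theorem. Indeed, by Strassen's result some tensor power has a decomposition of the required rank, which we may take over a number field. We apply it recursively, and simulate each operation in the number field by $O(1)$ operations with rational constants.

\medskip\noindent\emph{Step 1: sums that share one factor.}
Suppose that $T=\sum_{h=1}^MT_h$, with $T_h\in A_h\otimes B_h\otimes C$, $A=\bigoplus A_h$ and $B=\bigoplus B_h$. We claim that if $d>0$, then
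\begin{equation}\label{share}
\lambda(T)^{1/d}\ge\sum_h\lambda(T_h)^{1/d}.
\end{equation}

Multiply $T$ by the tensor whose support is the set of triples with sum $0$ in $\zz/5M\zz$. By the Fourier transform, this tensor has value $5M$. In $A_h$, $B_h$ and $C$, keep only the new indices of the form $u-2h$, $-v$ and $2g$ respectively, where $1\le u,v,g\le M$. The remaining terms satisfy $u-v+2(g-h)=0$ in $\zz$.

Give these indices the weights $hu-h^2$, $-hv$ and $g^2$. The weight of a term is then $(g-h)^2$, so we can degenerate to the terms with $g=h$ and $u=v$. They form the direct sum of the $T_h$, multiplied by an identity matrix of size $M$ between $A$ and $B$. Hence $5M\lambda(T)\ge M^d\sum_h\lambda(T_h)$.

Apply this inequality to the part of $T^{\otimes n}$ in which each $T_h$ occurs $n_h$ times. We get
$$5\lambda(T)^n\ge\binom n{n_1,\ldots,n_M}^d\prod_h\lambda(T_h)^{n_h}.$$
Choosing the best $(n_h)$ and letting $n\to\infty$ proves~(\ref{share}).

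\medskip\noindent\emph{Step 2: polynomial multiplication.}
Let $V_b$ be the space of polynomials in $s$ of degree less than $b$. Consider the multiplication $V_a\times V_b\to V_{a+b-1}$, with the first factor in $C$, the second in $A$ and the product in $B$. Let $\lambda(a,b)$ be its value, and let $\lambda'(a,b)$ be its value when $A$ and $B$ are exchanged. By interpolation its rank is at most $a+b-1$. So $\Gamma=\sqrt{\lambda\lambda'}$ satisfies $1\le\Gamma(a,b)\le a+b-1$. We claim that
\begin{align}
\Gamma(a,b+1)&\ge\Gamma(a,b)\Bigl(1+\frac1{b+a/2}\Bigr)^{d},\label{inb}\\
\Gamma(a+1,b)&\ge\Gamma(a,b)\Bigl(1+\frac1{a+b}\Bigr)^{(e+f)/2}.\label{ina}
\end{align}
The values $\lambda$ and $\lambda'$ are nondecreasing in $a$ and $b$. This is all that is needed below when one of the exponents $d,e,f$ vanishes.

View the tensor as a family of linear maps indexed by $C$. Suppose that all maps of a family send a subspace of the source into a subspace of the target. Then the family is block triangular, and it degenerates to the sum of its diagonal blocks. Inequality~(\ref{share}) applies to this sum.

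First let $V_a$ act on $V_b\oplus V_b$. The pairs $(sw,-w)$ with $w\in V_{b-1}$ give one diagonal block. The quotient map $(w_1,w_2)\mapsto w_1+sw_2$ onto $V_{b+1}$ gives the other. Hence
$$2\lambda(a,b)^{1/d}\ge\lambda(a,b+1)^{1/d}+\lambda(a,b-1)^{1/d}.$$
So $\lambda^{1/d}$ is concave in $b$. The same holds for $\lambda'^{1/d}$, and thus for their geometric mean $\phi(b)=\Gamma(a,b)^{1/d}$.

Next let $V_a$ act on $V_{3b+a-1}$. The first $b$ monomials and the last $b$ monomials give two copies of the multiplication $V_a\times V_b$, with disjoint images. The quotient has a source of dimension $a+b-1$ and a target of dimension $b$. It is the same tensor with $A$ and $B$ exchanged. Hence
$$\lambda(a,3b+a-1)^{1/d}\ge2\lambda(a,b)^{1/d}+\lambda'(a,b)^{1/d},$$
and symmetrically for $\lambda'$. Since $(2x+x')(2x'+x)\ge9xx'$, we obtain $\phi(3b+a-1)\ge3\phi(b)$.

The substitution $b\mapsto3b+a-1$ triples $b+(a-1)/2$. Iterating it, we see that the slope of $\phi$ at infinity is at least $\phi(b)/(b+(a-1)/2)$. By concavity, $\phi(b+1)-\phi(b)$ is at least this slope. This proves~(\ref{inb}).

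For~(\ref{ina}) we exchange the roles of the two factors. As above, $\lambda(a,b)^{1/f}$ is concave in $a$. In $V_{M(a+b-1)}$, keep $M$ runs of $a$ consecutive monomials, starting at the multiples of $a+b-1$. Their products with $V_b$ have disjoint supports. By~(\ref{share}), with $A$ as the shared factor,
$$\lambda(M(a+b-1),b)^{1/f}\ge M\lambda(a,b)^{1/f}.$$
The slope at infinity is thus at least $\lambda(a,b)^{1/f}/(a+b-1)$, and so
$$\lambda(a+1,b)\ge\lambda(a,b)\Bigl(1+\frac1{a+b}\Bigr)^f.$$
The same inequality holds for $\lambda'$, with $e$ in place of $f$. This proves~(\ref{ina}).

\medskip\noindent\emph{Step 3: growth along a ray.}
Write $k=2\rho+1$. We go from $(a,\rho a)$ to $(a+1,\rho a+\rho)$ by one application of~(\ref{ina}) and $\rho$ applications of~(\ref{inb}). This increases $\ln\Gamma$ by at least $\theta/a-O(1/a^2)$, where
$$\theta=\frac{e+f}{2(1+\rho)}+\frac{\rho\,d}{\rho+1/2}.$$
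Since $\Gamma(a,\rho a)\le(1+\rho)a$ for all $a$, we must have $\theta\le1$. Multiplying by $2(1+\rho)=k+1$ gives
$$(k-1/k)\,d+e+f\le k+1.$$
As $d\le1$, inequality~(\ref{goal}) follows.~$\Box$

\end{document}
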